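\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\Eh}{\hat E}
\newcommand{\Yh}{\hat Y}
\newcommand{\Zh}{\hat Z}
\newcommand{\Qh}{\hat Q}
\newcommand{\nh}{\hat\nabla}
\newcommand{\Dh}{\hat\Delta}
\newcommand{\ba}{\mathbf a}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{The Nahm transform of doubly periodic monopoles\\ is an isometric involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Nahm transform is an involution on the monopoles over $\R\times T^2$ that have Dirac singularities, bounded curvature at infinity and no flat factor, and that it preserves the $L^2$ hyperk\"ahler metric. No genericity is assumed. The transform exchanges the two coordinates of the spectral curve, and it follows that every log-symplectic birational map of the plane is covered by an isometry of monopoles.
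\end{abstract}

\section{Introduction}

Fix a closed subgroup $\Lambda$ of $\R^4$, and let $\Lambda^*$ be the group of linear forms taking $\Lambda$ into $2\pi\Z$. Nahm's principle \cite{Nahm} makes two predictions:
\begin{enumerate}
\item with suitable boundary conditions, $\Lambda$-invariant anti-self-dual connections on $\R^4$ correspond bijectively to $\Lambda^*$-invariant ones on ${\R^4}^*$;
\item the correspondence preserves the $L^2$ metrics.
\end{enumerate}

Up to exchanging $\Lambda$ and $\Lambda^*$, there are nine types of subgroup. For eight of them an inversion theorem is available, at least for generic boundary conditions. They give instantons on $\R^4$ \cite{ADHM,CG}, monopoles on $\R^3$ \cite{Hitchin,Nakajima}, calorons \cite{CH0}, instantons on $T^4$ \cite{Schenk,BvB}, doubly periodic instantons \cite{BJ,M14}, periodic monopoles \cite{CK}, Hitchin's equations on the plane \cite{Szabo}, and spatially periodic instantons. In the last case, Charbonneau \cite{Charbonneau} constructed the transform and found the poles of its Higgs field, Charbonneau and Hurtubise \cite{CH} inverted it for generic limits, and Yoshino \cite{Yoshino} constructed it for all limits.

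The ninth type is $\Lambda\cong\R\times\Z^2$. It is its own dual, and the solutions are the \emph{doubly periodic monopoles}, or monopole walls. They are circle-invariant instantons on $\R\times T^3$, but their energy is usually infinite and their Higgs field grows linearly, so the results just quoted do not apply. Ward \cite{Ward} and Cherkis and Ward \cite{CW} described their Nahm transform and its effect on spectral curves. They argued, at a physicist's level of rigor, that it is part of an isometric action of the modular group on the moduli spaces; see also \cite{Cherkis}. Mochizuki \cite{M19} classified doubly periodic monopoles with Dirac singularities and bounded curvature by parabolic $q$-difference modules. To our knowledge, neither prediction has been proved for this $\Lambda$, even for generic boundary conditions.

We prove both, for all monopoles with Dirac singularities and bounded curvature. The weights of the singularities are arbitrary, and no asymptotic form is imposed at infinity. The metric statement concerns the space of $L^2$ deformations of a monopole and the derivative of the transform. It holds at every monopole, and we do not discuss which moduli spaces are manifolds.

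The algebra comes from earlier work. The dual zero modes are obtained by applying the Green's operator to the original ones, as in \cite{CG,Schenk,BvB}, where identities like those of Section \ref{sec:formal} appear. The poles of the transform arise by the mechanism of \cite{Charbonneau}, and are recognized, as in \cite{Yoshino}, by the criterion of Mochizuki and Yoshino \cite{MY}. Three further ideas remove the need for genericity. First, Simpson's main estimate for harmonic bundles \cite{Simpson}, with the asymptotic orthogonality that Mochizuki uses alongside it, is applied to a differential operator on a circle. This replaces a classification of the ends. Second, the exact value of a normalization constant replaces the index theorem in the proof of inversion. Third, an explicit potential for the variation of the dual zero modes gives the isometry for deformations that are only square-integrable.

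The plan is the following. Section \ref{sec:mono} sets up the language, and Section \ref{sec:formal} collects the formal identities. Sections \ref{sec:asym} and \ref{sec:fred} contain the estimates. The main theorem is stated in Section \ref{sec:main}, where its first part is proved. Inversion is proved in Section \ref{sec:recip}, the isometry in Section \ref{sec:metric}, and the statements on spectral curves in Section \ref{sec:spec}.

\section{Doubly periodic monopoles}\label{sec:mono}

Let $T=\R^2/\Lambda_T$ be a flat torus. After rescaling, we take its area to be $2\pi$. Let $Y=\R\times T$, with coordinates $t=x_0$ on $\R$ and $(x_1,x_2)$ on $T$. Thus $Y=\R^4/\Lambda$ for $\Lambda=\Lambda_T\oplus\R\partial_3$.

Let $Z\subset Y$ be finite, and let $\rho$ be the smaller of $1$ and the distance to $Z$. A \emph{doubly periodic monopole} is a Hermitian bundle $E$ on $Y\setminus Z$, with a unitary connection $A$ and a skew-Hermitian endomorphism $\Phi$, such that
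\begin{itemize}
\item $\nabla_A\Phi=*F_A$;
\item $|\Phi|=O(1/\rho)$ near $Z$;
\item $F_A$ is bounded outside a neighborhood of $Z$.
\end{itemize}
We identify monopoles that agree outside a finite set. Morphisms are parallel bundle maps commuting with the Higgs fields. We say that $E$ has a \emph{flat factor} if it has a parallel line subbundle on which $A$ is flat and $\Phi$ is a constant scalar.

Write $\nabla_3=\Phi$, and set
\[
D_1=\nabla_0+i\nabla_1,\qquad D_2=\nabla_2-i\nabla_3 .
\]
The Bogomolny equation becomes
\begin{equation}\label{asd}
[D_1,D_2]=0,\qquad [D_1,D_1^*]+[D_2,D_2^*]=0 .
\end{equation}
This is anti-self-duality for a $\Lambda$-invariant connection on $\R^4$, oriented by $dx_3\,dx_0\,dx_1\,dx_2$.

Let $S=\C^2$. Repeated Greek indices are summed from $0$ to $3$. The Dirac operator on $E\otimes S$ is
\begin{equation}\label{Q}
Q=e_\mu\nabla_\mu=\begin{pmatrix}D_1&D_2^*\\ D_2&-D_1^*\end{pmatrix},\qquad Q^*=-e_\mu^*\nabla_\mu ,
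\end{equation}
where $e_0=1,e_1,e_2,e_3$ is an orthonormal basis of the quaternions. Equation (\ref{asd}) says that $Q^*Q$ is the scalar operator $\Delta=-\nabla_\mu\nabla_\mu$. Changing coordinates by an element of $\mathrm{SO}(4)$ only multiplies $Q$ on each side by a unit quaternion. For any quaternion $h$ we have
\begin{equation}\label{quat}
e_\mu^*\,h\,e_\mu^*=-2h^*,\qquad e_\mu\,h\,e_\mu^*=4\operatorname{Re}h .
\end{equation}

\subsection{Deformations}
For a quadruple $a=(a_\mu)$ of skew-Hermitian endomorphisms of $E$, put $\ba=e_\mu a_\mu$ and $\bar\ba=e_\mu^*a_\mu$. The space of $L^2$ deformations of $E$ is
\[
\HH(E)=\{a\in L^2\mid e_\mu^*\nabla_\mu\ba=0\},\qquad \|a\|^2=-\int_Y\tr a_\mu a_\mu .
\]
The imaginary part of the equation is the linearized Bogomolny equation, and its real part is the gauge condition $\nabla_\mu a_\mu=0$. The quaternions act on $\HH(E)$ by right multiplication on $\ba$. This norm and this action are what is meant by the $L^2$ hyperk\"ahler metric.

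\begin{lemma}\label{lem:sing}
An $L^2$ solution of $Q^*\psi=0$ satisfies $|\psi|\le C\rho^{-1/2}\|\psi\|$ near $Z$. An element of $\HH(E)$ is $O(\rho^{-1/2})$ and tends to $0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
Near a point of $Z$, the Hopf map lifts the monopole to a circle-invariant instanton on a punctured ball in $\R^4$ \cite{Kronheimer}. By the theorem of Mochizuki and Yoshino \cite{MY}, the condition $|\Phi|=O(1/\rho)$ is equivalent to the singularity being of Dirac type, that is, to the lift extending smoothly over the origin. Solutions of $Q^*\psi=0$ lift to harmonic spinors. The lift preserves the $L^2$ norm and multiplies the pointwise norm by $\rho^{1/2}$, up to constants. An isolated singularity of an $L^2$ harmonic spinor is removable, so the first claim follows from the elliptic estimate upstairs.

The same applies to $a\in\HH(E)$, which is a harmonic spinor with values in $\operatorname{End}E$. At infinity, the Weitzenb\"ock formula gives $|\Delta a|\le C|a|$, because the curvature is bounded. Kato's inequality and the mean value inequality then bound $|a|$ by its $L^2$ norm on a unit ball.
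\end{proof}

\subsection{Spectral curves}
Choose a primitive vector $v\in\Lambda_T$, of length $\ell$, and rotate the coordinates so that $v=\ell\partial_2$. The circles in the direction $v$ are parameterized by
\[
p=e^{\ell w}\in\C^*,\qquad w=x_0+ix_1 .
\]
Let $M$ be the holonomy of $D_2$ around such a circle, so that $u(x_2+\ell)=Mu(x_2)$ when $D_2u=0$. Since $[D_1,D_2]=0$, the coefficients of $\det(q-M)$ are holomorphic in $p$ away from $p(Z)$. The bounds $|\Phi|=O(|t|)$ at infinity and $|\Phi|=O(1/\rho)$ near $Z$ make them rational. The \emph{spectral curve} $\Sigma(E)$ is the closure in $(\C^*)^2$ of the curve $\det(q-M(p))=0$, counted with multiplicity.

\section{The formal transform}\label{sec:formal}

For $z\in{\R^4}^*$, twist the monopole by replacing $\nabla_\mu$ with $\nabla_\mu+iz_\mu$. Except in Section \ref{sec:asym}, the symbols $\nabla$, $D_j$, $Q$ and $\Delta$ now denote the twisted operators on $Y$, and $\nabla^A$ denotes the untwisted connection. The norm $|\nabla u|$ includes the component $\nabla_3u$.

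The group $\Lambda^*$ is generated by the $z_0$-axis and a lattice in the $(z_1,z_2)$-plane. The quotient $\Yh={\R^4}^*/\Lambda^*$ is again the product of a line and a torus of area $2\pi$. On it, the coordinates $(z_3,z_2,z_1,z_0)$ play the role of $(x_0,x_1,x_2,x_3)$. This permutation preserves the orientation.

Let $\W$ be the space of sections $u$ of $E$, or of $E\otimes S$, with $u$ and $\nabla u$ in $L^2$. Kato's and Hardy's inequalities give $u/\rho\in L^2$. Hence sections with compact support in $Y\setminus Z$ are dense in $\W$, and $\|Qu\|=\|\nabla u\|$ on $\W$.

Call $z$ \emph{regular} if $\|u\|\le C\|\nabla u\|$ on $\W$. At such a point the Green's operator $G=\Delta^{-1}\colon\W^*\to\W$ exists, and
\[
P=1-QGQ^*
\]
is the orthogonal projection of $L^2$ onto
\[
\Eh_z=(Q\W)^\perp=\{\text{$L^2$ solutions of $Q^*\psi=0$ on $Y\setminus Z$}\}.
\]
Both $G$ and $P$ depend smoothly on $z$. We assume in this section that $\Eh_z$ has finite dimension; this is proved in Section \ref{sec:fred}.

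The bundle $\Eh$ carries the connection $\nh_\mu=P\,\partial/\partial z_\mu$. For $\gamma\in\Lambda^*$, multiplication by $e^{-i\gamma\cdot x}$ maps $\Eh_z$ to $\Eh_{z+\gamma}$ and preserves this connection. So $\Eh$ descends to the regular part of $\Yh$, with Higgs field $\hat\Phi=-iPtP$. This is the \emph{Nahm transform} of $E$.

From here on, $\psi$ denotes the inclusion of $\Eh_z$ in $L^2$, and
\[
\chi=G\psi .
\]
We regard $\psi$ and $\chi$ as smooth functions of $(x,z)$ with values in $\Hom(\Eh_z,E_x\otimes S)$. Thus $\int_Y\psi^*\psi=1$. On such functions, $\nh$ acts through the factor $\Eh^*$, and
\begin{equation}\label{comm}
[\nh_\mu,\nabla_\nu]=i\delta_{\mu\nu},\qquad \frac{\partial G}{\partial z_\mu}=2i\,G\nabla_\mu G .
\end{equation}
Put $\Qh=e_\mu\nh_\mu$, $\Qh^*=-e_\mu^*\nh_\mu$ and $\Dh=-\nh_\mu\nh_\mu$.

\begin{lemma}\label{lem:formal}
The connection $\nh$ is anti-self-dual, and its curvature is bounded by a constant times the norm of $G$ on $L^2$. Moreover,
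\begin{align}
\nh_\mu\psi&=ie_\nu e_\mu^*\nabla_\nu\chi,\label{f1}\\
\Qh^*\chi&=0,\label{f2}\\
\Qh(e_\kappa^*\psi)&=4i\nabla_\kappa\chi,\label{f3}\\
\Dh\psi&=4\chi .\label{f4}
\end{align}
\end{lemma}

\begin{proof}
Differentiating $Q^*\psi=0$ gives $Q^*\nh_\mu\psi=ie_\mu^*\psi$. As $P\nh_\mu\psi=0$, we get $\nh_\mu\psi=iQGe_\mu^*\psi$, which is (\ref{f1}). The curvature is therefore
\[
\hat F_{\mu\nu}=\int_Y\bigl((\nh_\mu\psi)^*\nh_\nu\psi-(\nh_\nu\psi)^*\nh_\mu\psi\bigr)
=\int_Y\psi^*(e_\mu e_\nu^*-e_\nu e_\mu^*)G\psi .
\]
It is anti-self-dual, because the skew parts of $e_\mu e_\nu^*$ and of $e_\mu^*e_\nu$ have opposite dualities. In particular $\Qh^*\Qh=\Dh$.

By (\ref{comm}) and (\ref{f1}),
\[
\nh_\mu\chi=iG(2\nabla_\mu\chi+e_\nu e_\mu^*\nabla_\nu\chi).
\]
Multiplying by $e_\mu^*$ and using the first identity in (\ref{quat}) gives (\ref{f2}). The second identity in (\ref{quat}) turns (\ref{f1}) into (\ref{f3}). Finally, apply $\Qh^*$ to (\ref{f3}). By (\ref{comm}) and (\ref{f2}), the right-hand side becomes $4e_\kappa^*\chi$, which proves (\ref{f4}).
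\end{proof}

Let $\tr_S$ be the trace over $S$, and let $\partial^2=\sum_\mu\partial^2/\partial z_\mu^2$.

\begin{lemma}\label{lem:GPG}
We have $\tr_S(GPG)=-\frac14\partial^2G$.
\end{lemma}

\begin{proof}
Since $P=1+e_\mu e_\nu^*\nabla_\mu G\nabla_\nu$, the left-hand side is $2G^2+2G\nabla_\mu G\nabla_\mu G$. By (\ref{comm}), we have $\partial^2G=-8G^2-8G\nabla_\mu G\nabla_\mu G$.
\end{proof}

\section{Asymptotics of the holonomy}\label{sec:asym}

In this section the operators are untwisted, and a primitive vector $v=\ell\partial_2$ is fixed. For $|t|$ large, let $D_2(w)$ be the operator $D_2$ on $L^2$ sections over the circle above $w$. It has compact resolvent, and $D_2(w)+\zeta$ fails to be invertible exactly when $e^{\ell\zeta}$ is an eigenvalue of $M$.

At each end of $Y$, the eigenvalues of $M$ are Puiseux series in $p$. So there is a family of affine functions
\[
\theta_k(w)=\alpha_kw+\beta_k,\qquad\alpha_k\in\R,
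\]
finite modulo $(2\pi i/\ell)\Z$, such that each of these values of $\zeta$ is within $O(e^{-c|t|})$ of some $\theta_k(w)$. There is also an $\varepsilon>0$ such that distinct functions $\theta_k$ differ by at least $6\varepsilon$ for $|t|$ large.

The next theorem is all we need to know about the ends of a monopole.

\begin{theorem}\label{thm:res}
There is a constant $C$ with the following property. If $|t|\ge C$ and $d=\min_k|\zeta-\theta_k(w)|$ is at least $C/|t|$, then
\[
\|(D_2(w)+\zeta)^{-1}\|\le C/\min(d,1).
\]
\end{theorem}

\begin{proof}
We work at the end $t\to+\infty$, on a half-plane $t\ge t_0$ in the variable $w$.

We first show that the resolvent is bounded, uniformly in $w$, at any fixed distance from the spectrum. Since $\nabla\Phi$ is bounded, the eigenvalues of $\Phi$ vary by a bounded amount around a circle. Given $\zeta$, we can thus add a bounded real number to it and get $\zeta_0$ such that the eigenvalues of $H=-i\Phi+\operatorname{Re}\zeta_0$ on the circle have square at least $1+\sup|\nabla\Phi|$. With $\nabla'=\nabla_2+i\operatorname{Im}\zeta$,
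\[
\|(D_2+\zeta_0)u\|^2=\|\nabla'u\|^2+\|Hu\|^2-\langle(\nabla_2H)u,u\rangle\ge\|\nabla'u\|^2+\|u\|^2 .
\]
The same bound holds for the adjoint. Choose a unitary frame in which $\nabla'$ has a bounded constant connection matrix. Then $R_0=(D_2+\zeta_0)^{-1}$ and its adjoint are uniformly bounded from $L^2$ to $W^{1,2}$. The operators $R_0$ therefore form a relatively compact set of compact operators.

Suppose that $(D_2+\zeta)^{-1}$ is unbounded along a sequence of pairs $(w,\zeta)$. Along a subsequence, $1+(\zeta-\zeta_0)R_0$ converges to a non-invertible operator. Nonzero eigenvalues of compact operators persist under perturbation, so the distance from $-\zeta$ to the spectrum of $D_2(w)$ tends to $0$. This proves the claim.

Now fix $k$, and put $D=D_2+\theta_k$. Let $\Pi$ be the Riesz projection of $D$ for the disc of radius $\varepsilon$ about $0$. Its rank is at most that of $E$. By the claim, $\Pi$ and $D\Pi$ are uniformly bounded. Both commute with $D_1$ and with $D$.

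Let $f$ be either of these two operators. We write $|\cdot|$ for the Hilbert--Schmidt norm and $\partial_w^2$ for $\partial_0^2+\partial_1^2$. From $[D_1,f]=0$ and (\ref{asd}) we get
\[
(\nabla_0^2+\nabla_1^2)f=\tfrac12[[D,D^*],f]=\tfrac12[D,[D^*,f]],
\]
and hence
\begin{equation}\label{simpson}
\partial_w^2|f|^2\ge|[D^*,f]|^2 .
\end{equation}

With respect to the image of $\Pi$ and its orthogonal complement, write
\[
D=\begin{pmatrix}N&B\\0&D'\end{pmatrix},\qquad
\Pi=\begin{pmatrix}1&R\\0&0\end{pmatrix},\qquad
D\Pi=\begin{pmatrix}N&NR\\0&0\end{pmatrix}.
\]
The block $B$ is uniformly bounded. Indeed, $[D,D^*]$ is bounded, so $D^*$ is bounded on the image of $\Pi$. The block $R$ is the contour integral of $(\eta-N)^{-1}B(\eta-D')^{-1}$ over $|\eta|=\varepsilon$, so $|R|\le C|B|$.

The lower left block of $[D^*,\Pi]$ is $B^*$, and $|\Pi|^2$ differs from $|R|^2$ by a constant. So (\ref{simpson}) gives $\partial_w^2|R|^2\ge c|R|^2$. Since $R$ is bounded, the maximum principle on the half-plane shows that $R$ decays exponentially in $t$.

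The upper left block of $[D^*,D\Pi]$ is $[N^*,N]-NRB^*$. Henrici's inequality \cite{Henrici} states that a matrix $N$ with eigenvalues $n_j$ satisfies
\[
|N|^2-\textstyle\sum|n_j|^2\le C|[N^*,N]|,
\]
with $C$ depending only on the size of $N$. Our eigenvalues $n_j$ decay exponentially. By (\ref{simpson}), the bounded function $\varphi=|D\Pi|^2$ thus satisfies
\[
\partial_w^2\varphi\ge c\varphi^2-Ce^{-ct}.
\]
For $C_1$ large, $C_1/(t-t_0)^2$ satisfies the opposite inequality. The positive part of $\varphi-C_1/(t-t_0)^2$ is then bounded, subharmonic, and zero near $t=t_0$. So it vanishes, and $|N|=O(1/t)$.

If $d\ge2\varepsilon$, the theorem follows from the claim. Otherwise let $\theta_k$ be the nearest function to $\zeta$. On the kernel of $\Pi$, the resolvent is bounded by the claim and Cauchy's formula on the circle of radius $3\varepsilon$ about $\theta_k$. On the image of $\Pi$, it is $(N+\zeta-\theta_k)^{-1}$, whose norm is at most $2/d$ once $d\ge2|N|$.
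\end{proof}

\section{Fredholmness of the Dirac operator}\label{sec:fred}

Twisting by $z$ adds $\zeta=z_3+iz_2$ to $D_2$. Let $d_v(z)$ be the distance from $\zeta$ to the set of those $\theta_k$, at either end, that are constant. It is the distance from $z$ to a finite union of parallel circles in $\Yh$, and is infinite if there are none.

Fix a basis $v,v'$ of $\Lambda_T$. The circles for $v$ and for $v'$ have different directions, so the set
\[
\Zh=\{z\in\Yh\mid d_v(z)=d_{v'}(z)=0\}
\]
is finite. Let $\lambda$ be the smaller of $1$ and the distance from $z$ to $\Zh$. Then $\max(d_v,d_{v'})\ge c\lambda$.

Suppose that $z\notin\Zh$ and that $z_3$ stays in a bounded interval. Use whichever of $v$ and $v'$ gives the larger distance. The nonconstant $\theta_k$ tend to infinity with $|t|$, so Theorem \ref{thm:res} gives
\begin{equation}\label{inv}
\|D_2^{-1}\|\le C/\lambda\quad\text{on each circle with }|t|\ge L:=C/\lambda ,
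\end{equation}
for the twisted operator $D_2$.

\begin{lemma}\label{lem:gap}
There is a $c>0$ such that $\|\nabla u\|\ge c\lambda\|u\|$ for all $z$ and all $u\in\W$.
\end{lemma}

\begin{proof}
Suppose first that $z_3$ is bounded. Since $|D_2u|^2\le2|\nabla u|^2$, inequality (\ref{inv}) bounds the norm of $\lambda u$ on $|t|\ge L$. Poincar\'e's inequality in the variable $t$, applied to $|u|$ on $|t|\le2L$, bounds the rest.

Now let $|z_3|$ be large, so that $\zeta$ is far from the constant $\theta_k$. Cut $Y$ into slabs of width $1$. In each slab, the circles on which some nonconstant $\theta_k$ is within $\eta$ of $\zeta$ fill a volume $O(\eta^2)$. Fix $\eta$ so that this is less than half of the slab. By Theorem \ref{thm:res}, $D_2^{-1}$ is bounded on the other circles, provided $|t|\ge t_1$ for some $t_1$ independent of $z$. On $|t|\le t_1+1$, we have $|\nabla_3u|\ge|u|$ outside a small neighborhood of $Z$, once $|z_3|$ is large enough.

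So each slab has a subset, of at least half its volume, on which the $L^2$ norm of $u$ is controlled by the norm of $\nabla u$ on the slab. Poincar\'e's inequality for $|u|$ extends the bound to the whole slab. Summing over the slabs ends the proof.
\end{proof}

Every point outside $\Zh$ is therefore regular.

\begin{lemma}\label{lem:decay}
For $z\notin\Zh$, the space $\Eh_z$ has finite dimension. For $z_3$ in a bounded interval, each $\phi\in\Eh_z$ satisfies
\[
\|e^{c\lambda|t|}\phi\|\le C\|\phi\| .
\]
\end{lemma}

\begin{proof}
Write $\phi=(\phi_1,\phi_2)$. By (\ref{Q}), we have $D_1\phi_2=D_2\phi_1$. On $|t|\ge L$, put $u=D_2^{-1}\phi_2$. Then $D_1u=\phi_1$ as well, and $\|u\|\le C\|\phi\|/\lambda$.

Let $\beta(t)$ vanish for $|t|\le L$ and equal $1$ for $|t|\ge2L$, with $|\beta'|\le C\lambda$. The section $\xi=(\beta u,0)$ and its image $Q\xi$ are in $L^2$. Cutting off at infinity and using $\|Q\cdot\|=\|\nabla\cdot\|$ shows that $\xi\in\W$. We have
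\[
\phi=\phi'+Q\xi,
\]
where $\phi'$ is supported in $|t|\le2L$ and $\|\phi'\|\le C\|\phi\|$.

Let $f=c\lambda\min(|t|,m)$ and $\eta=e^f\xi$. Since $\phi$ is orthogonal to $Q(e^{2f}\xi)$,
\[
\langle e^f\phi'+Q\eta-f'\eta,\ Q\eta+f'\eta\rangle=0 .
\]
For $c$ small, Lemma \ref{lem:gap} gives $\|f'\eta\|\le\frac14\|Q\eta\|$. Hence $\|Q\eta\|\le C\|e^f\phi'\|$, and so $\|e^f\phi\|\le C\|e^f\phi'\|$. The function $f$ is bounded on the support of $\phi'$, uniformly in $\lambda$ and $m$. Letting $m\to\infty$ gives the estimate.

This estimate, Lemma \ref{lem:sing} and interior regularity make the unit ball of $\Eh_z$ compact.
\end{proof}

The last two lemmas of this section use the absence of flat factors.

\begin{lemma}\label{lem:poin}
If $E$ has no flat factor, then for each $L$ there is a $C_L$ such that
\[
\|u/\rho\|_{L^2(|t|\le L)}\le C_L\|\nabla u\|
\]
for all $z\in{\R^4}^*$ and all $u\in\W$.
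\end{lemma}

\begin{proof}
By Hardy's inequality, it is enough to prove the bound without the factor $1/\rho$. By periodicity and Lemma \ref{lem:gap}, we may keep $z$ in a compact set. If the bound fails, there are sections $u_n$ of norm $1$ on $|t|\le L$ with $\|\nabla u_n\|\to0$ at points $z_n\to z$. The functions $|u_n|$ are bounded in $W^{1,2}_{\mathrm{loc}}(Y)$, so they do not concentrate at $Z$. A subsequence converges to a nonzero section with $\nabla u=0$ at $z$. This section spans a flat factor.
\end{proof}

\begin{lemma}\label{lem:local}
Suppose $E$ has no flat factor. Let $K\subset Y\setminus Z$ be compact, and keep $z_0,z_1,z_2$ bounded. In every norm $C^k(K)$:
\begin{enumerate}
\item $\psi=O(1)$ and $\chi=O(1/\lambda)$ for bounded $z_3$;
\item $\psi$ and $\chi$ decay faster than any power of $|z_3|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem:gap} gives $\|\nabla\chi\|\le C/\lambda$. The first claim then follows from Lemma \ref{lem:poin} and elliptic estimates for $Q^*\psi=0$ and $\Delta\chi=\psi$.

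For the second, suppose that $|\Delta u|\le C|u|+|f|$ near $K$. Pairing $\Delta u$ with $\beta^2u$, for a cutoff $\beta$, gives
\[
\int\beta^2|(\Phi+iz_3)u|^2\le\int(|d\beta|^2+C\beta^2)|u|^2+\int\beta^2|f||u| .
\]
If $f$ decays faster than any power of $|z_3|$, each shrinking of the domain therefore gains a factor $1/|z_3|$ in the $L^2$ norm of $u$. Elliptic estimates lose only fixed powers of $|z_3|$. Apply this to $\psi$, for which $QQ^*\psi=0$ gives $|\Delta\psi|\le C|\psi|$ near $K$, and then to $\chi$.
\end{proof}

\section{Nahm transform: monopoles to monopoles}\label{sec:main}

We can now state the main result. Recall that $T$ has area $2\pi$.

\begin{theorem}\label{thm:main}
Let $E$ be a doubly periodic monopole on $Y$ without flat factors.
\begin{enumerate}
\item Its Nahm transform $\Eh$ is a doubly periodic monopole on $\Yh$ without flat factors.
\item There is a natural unitary isomorphism of monopoles from $E$ to the transform of $\Eh$. So the transform is an equivalence between the categories of monopoles without flat factors on $Y$ and on $\Yh$.
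\item The derivative of the transform is a quaternion-linear isometry $a\mapsto\hat a$ of $\HH(E)$ onto $\HH(\Eh)$.
\item For each primitive $v\in\Lambda_T$, the curves $\Sigma(E)$ and $\Sigma(\Eh)$ are exchanged by $(p,q)\mapsto(q,p)$, with multiplicities, apart from components on which $p$ or $q$ is constant.
\end{enumerate}
\end{theorem}

In part 3, ``derivative'' has the following meaning. Suppose that a family of monopoles through $E$ is differentiable in the norm $\sup\rho|\cdot|$, with velocity $a\in\HH(E)$. Then, in a suitable gauge, the transformed family is differentiable on $\Yh\setminus\Zh$ with velocity $\hat a$. In particular, the transform preserves the $L^2$ length of such paths. In part 4, the curve $\Sigma(\Eh)$ is formed with the circles in the direction $z_1$.

\begin{proof}
By Lemmas \ref{lem:gap} and \ref{lem:decay}, $\Eh$ is a bundle of finite rank on $\Yh\setminus\Zh$. By Lemma \ref{lem:formal} it solves the Bogomolny equation, and by Lemma \ref{lem:gap} its curvature is bounded outside a neighborhood of $\Zh$. Lemma \ref{lem:decay} gives
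\[
|\hat\Phi|=|PtP|\le C/\lambda
\]
near $\Zh$. So $\Eh$ is a doubly periodic monopole.

Suppose that $\Eh$ has a flat factor. Fix $x\in Y\setminus Z$ and restrict $\chi(x,\cdot)$ to this factor. By (\ref{f2}) and Lemma \ref{lem:local}, we get an $L^2$ solution of a flat Dirac equation on $\Yh\setminus\Zh$. Its singularities are removable, and the square of its norm is subharmonic and integrable on $\Yh$. So it vanishes. As this holds for every $x$, the map $\psi=\Delta\chi$ also vanishes on the factor, which is absurd. This proves part 1.

Parts 2, 3 and 4 are proved in Sections \ref{sec:recip}, \ref{sec:metric} and \ref{sec:spec}.
\end{proof}

\section{Reciprocity}\label{sec:recip}

From now on, $E$ has no flat factor. Equation (\ref{f2}) says that $\chi(x,\cdot)$ is a family of harmonic spinors on $\Yh$. We compute their norms exactly.

\begin{lemma}\label{lem:norm}
For every $x\in Y\setminus Z$, we have $\int_{\Yh}\tr_S\chi\chi^*=\frac14$ in $\operatorname{End}E_x$.
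\end{lemma}

\begin{proof}
Let $u$ be a smooth section of $E$ with compact support in $Y\setminus Z$. Consider the function $g(z)=\langle Gu,u\rangle$ on ${\R^4}^*$. It is defined outside the preimage of $\Zh$, which is a locally finite union of lines. Since $P=\psi\psi^*$, Lemma \ref{lem:GPG} gives
\begin{equation}\label{lapg}
-\tfrac14\partial^2g=h,\qquad h(z)=\Bigl|\int_Y\chi^*u\Bigr|^2 .
\end{equation}

We compute the integral of $h$ in two ways. Replacing $z$ by $z+\gamma$ multiplies $\chi$ by $e^{-i\gamma\cdot x}$. Integrate first over $\gamma\in\Lambda^*$, using Plancherel's theorem on $Y$, whose constant is $2\pi\cdot\operatorname{area}(T)$. This gives
\begin{equation}\label{planch}
\int_{{\R^4}^*}h=4\pi^2\int_Y\int_{\Yh}|\chi^*u|^2 ,
\end{equation}
which is finite by Lemma \ref{lem:local}.

By Lemma \ref{lem:poin}, the form $\langle Gu_1,u_2\rangle$ is bounded by $C\|u_1\|\|u_2\|$ on sections supported in $\operatorname{supp}u$, uniformly in $z$. In particular $g$ is bounded. Lines have codimension $3$, so (\ref{lapg}) holds on all of ${\R^4}^*$ in the sense of distributions.

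Write $\Delta=|z|^2-J$. Here $J$ is a differential operator whose coefficients are $O(|z|)$ on $\operatorname{supp}u$. The section
\[
u'=|z|^{-2}\bigl(1+|z|^{-2}J+|z|^{-4}J^2\bigr)u
\]
satisfies $\Delta u'=u+O(|z|^{-3})$, with an error supported in $\operatorname{supp}u$. The uniform bound on $G$ then gives
\[
g(z)=|z|^{-2}\|u\|^2+O(|z|^{-3})\qquad\text{as }|z|\to\infty .
\]

Let $\beta$ have compact support and equal $1$ near the origin. Test (\ref{lapg}) against $\beta(z/r)$, and let $r\to\infty$. Since $\partial^2|z|^{-2}=-4\pi^2\delta_0$, we obtain $\int h=\pi^2\|u\|^2$.

Comparison with (\ref{planch}) gives $\int_Y\int_{\Yh}|\chi^*u|^2=\frac14\|u\|^2$ for all $u$. The integral in the statement is continuous in $x$, by Lemma \ref{lem:local}, so it equals $\frac14$ everywhere.
\end{proof}

Let $j$ be an antiunitary map of $S$ commuting with the quaternions. For $X\in\Hom(\Eh,E)\otimes S$, let $X^\dagger\in\Hom(E,\Eh)\otimes S$ be obtained by taking the adjoint in the first factor and applying $j$ in the second. For a quaternion $h$ and an endomorphism $b$ of $\Eh$,
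\begin{equation}\label{dagger}
(X^\dagger)^*\,b\,h\,X'^\dagger=\tr_S(h^*XbX'^*),\qquad \tr_S X^\dagger(X^\dagger)^*=X^*X .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 2]
Put
\begin{equation}\label{primes}
\psi'=2\,(e^{iz\cdot x}\chi)^\dagger,\qquad \chi'=\tfrac12\,(e^{iz\cdot x}\psi)^\dagger .
\end{equation}
These are invariant under $\Lambda^*$, so for fixed $x\in\R^4$ they are sections over $\Yh$. The operation $X\mapsto(e^{iz\cdot x}X)^\dagger$ carries $\nh_\mu$ to the connection of $\Eh$ twisted by $x$, and it carries $\nabla_\mu$ to $\nabla^A_\mu$.

Let $Q'$ and $G'$ be the Dirac and Green's operators of $\Eh$ twisted by $x$. Let $E'$ be the transform of $\Eh$. We keep $x$ outside $Z$ and outside the finite singular set of $E'$.

By (\ref{f1}) and Lemma \ref{lem:local}, the sections $\psi'$, $\chi'$ and the covariant derivative of $\chi'$ are in $L^2(\Yh)$. Indeed, they are $O(1/\lambda)$ near $\Zh$ and decay rapidly at infinity. So $\chi'$ belongs to the space $\W$ of $\Eh$. The same lemma shows that $\psi'$ depends smoothly on $x$ in $L^2(\Yh)$. We now read off four facts.
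\begin{itemize}
\item By (\ref{f2}), $\psi'$ maps $E_x$ to $E'_x$. It is equivariant under $\Lambda$.
\item By Lemma \ref{lem:norm} and (\ref{dagger}), this map is isometric.
\item By (\ref{f3}), each $\nabla^A_\kappa\psi'$ lies in the image of $Q'$, and so is orthogonal to $E'_x$. Thus $\psi'$ is a morphism of monopoles; the case $\kappa=3$ accounts for the Higgs fields.
\item By (\ref{f4}), $G'\psi'=\chi'$.
\end{itemize}

It remains to prove that $\psi'$ is onto. Let $E''$ be the orthogonal complement of its image in $E'$, and let $\psi''$ be the inclusion of $E''_x$ in $L^2(\Yh)$. By part 1, Lemma \ref{lem:norm} applies to $\Eh$. For $z\notin\Zh$ it gives
\[
\frac14=\int_Y\tr_S\chi'\chi'^*+\int_Y\tr_S(G'\psi'')(G'\psi'')^* .
\]
By (\ref{dagger}), the first integral is $\frac14\int_Y\psi^*\psi=\frac14$. So the second vanishes. Hence $G'\psi''=0$, and $E''=0$.

The construction commutes with morphisms, so the isomorphism is natural.
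\end{proof}

\section{The $L^2$ metric}\label{sec:metric}

We prove part 3 of Theorem \ref{thm:main}. Fix $a\in\HH(E)$. By Lemma \ref{lem:sing}, multiplication by $a$ is bounded from $\W$ to $L^2$.

\subsection{The derivative of the transform}
Replace $\nabla_\mu$ by $\nabla_\mu+\tau a_\mu$. For $z$ in a compact set of regular points and $\tau$ small, the operators $Q$, $G$ and $P$ depend smoothly on $(\tau,z)$. Because $a$ solves the linearized Bogomolny equation, we have $Q^*Q=\Delta+O(\tau^2)$ as operators $\W\to\W^*$. So the anti-self-duality of $\nh$ and the identities (\ref{f1})--(\ref{f4}) hold up to $O(\tau^2)$.

Trivialize $\Eh$ in the direction $\tau$ with the connection $P\,\partial/\partial\tau$, and write $\delta$ for the derivative at $\tau=0$. Differentiating $Q^*\psi=0$ gives
\begin{equation}\label{defV}
\delta\psi=QV,\qquad\text{where }V=G(\bar\ba\psi).
\end{equation}
The variation $\hat a_\mu$ of $\nh_\mu$ is the $(\tau,z_\mu)$ component of the curvature. Computing it as in Lemma \ref{lem:formal}, we find
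\begin{equation}\label{ahat}
\hat a_\mu=-i\int_Y\bigl(\psi^*a_\nu e_\nu e_\mu^*\chi-\chi^*a_\nu e_\mu e_\nu^*\psi\bigr).
\end{equation}
This computation uses only the first derivative of $Q\colon\W\to L^2$. So it also gives the velocity of the transform of any family as described after Theorem \ref{thm:main}.

\begin{lemma}\label{lem:lin}
The map $a\mapsto\hat a$ is quaternion-linear from $\HH(E)$ to $\HH(\Eh)$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $|\hat a(z)|^2\le C\int_Y|a|^2|\chi|^2$. Integrating over $\Yh$ and using Lemma \ref{lem:norm} shows that $\hat a\in L^2$.

Formula (\ref{ahat}) has the form $\hat a_\mu=\mathcal B(\ba e_\mu^*)$ with $\mathcal B$ real-linear. So $\hat\ba=e_\mu\mathcal B(\ba e_\mu^*)$, and this sum can be computed in any orthonormal basis of the quaternions. For a unit quaternion $h$, the basis $e_\mu h^*$ shows that $\ba h$ is sent to $\hat\ba h$.

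Since $\nh$ is anti-self-dual up to $O(\tau^2)$, the imaginary part of $e_\mu^*\nh_\mu\hat\ba$ vanishes. The same is true of $\hat\ba h$ for every $h$, so the real part vanishes too.
\end{proof}

\subsection{The variation of the dual zero modes}
By (\ref{defV}), the section $V$ is a potential for $\delta\psi$ on $Y$. The key fact is that it is also a potential for $\delta\chi$ on $\Yh$.

\begin{lemma}\label{lem:pot}
We have $\Qh V=2i\,\delta\chi$ and $\Dh V=-2i\,e_\mu^*\chi\hat a_\mu$.
\end{lemma}

\begin{proof}
The gauge condition gives $\delta G=2Ga_\mu\nabla_\mu G$. Hence
\[
\delta\chi=2Ga_\mu\nabla_\mu\chi+GQV .
\]
On the other hand, (\ref{comm}) and (\ref{f1}) give
\[
\nh_\kappa V=2iG\nabla_\kappa V+iGa_\mu e_\mu^*e_\nu e_\kappa^*\nabla_\nu\chi .
\]
Multiply by $e_\kappa$ and use (\ref{quat}). The result is $\Qh V=2iGQV+4iGa_\mu\nabla_\mu\chi$, which is the first identity.

The variation of $\nh_\mu$ acts on $\Hom(\Eh,E\otimes S)$ by $X\mapsto-X\hat a_\mu$. So the variation of (\ref{f2}) reads $\Qh^*\delta\chi=-e_\mu^*\chi\hat a_\mu$. Applying $\Qh^*$ to the first identity gives the second.
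\end{proof}

\begin{lemma}\label{lem:V}
In every norm $C^k(K)$, with $K\subset Y\setminus Z$ compact, $V=o(1/\lambda)$ as $\lambda\to0$, and $V$ decays faster than any power of $|z_3|$.
\end{lemma}

\begin{proof}
Given $\eta>0$, choose $L$ such that $|a|\le\eta$ for $|t|\ge L$. Lemmas \ref{lem:sing}, \ref{lem:gap} and \ref{lem:poin} give
\[
\|au\|\le(C_L'+C\eta/\lambda)\|\nabla u\|\qquad\text{for }u\in\W .
\]
By duality, $\|\nabla V\|\le C(C_L'+C\eta/\lambda)$. So $\|\nabla V\|$ is $o(1/\lambda)$ near $\Zh$ and is bounded for large $|z_3|$. Now apply Lemma \ref{lem:poin}, and argue as in Lemma \ref{lem:local} with the equation $\Delta V=\bar\ba\psi$.
\end{proof}

\subsection{The isometry}
The variation of (\ref{f3}) is
\[
\Qh(e_\kappa^*\delta\psi)-e_\mu e_\kappa^*\psi\hat a_\mu=4i(a_\kappa\chi+\nabla_\kappa\delta\chi).
\]
By Lemma \ref{lem:pot} and (\ref{comm}), we have $2i\nabla_\kappa\delta\chi=\Qh\nabla_\kappa V-ie_\kappa V$. Therefore
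\begin{equation}\label{key}
4i\,a_\kappa\chi=\Qh X_\kappa+2ie_\kappa V-e_\mu e_\kappa^*\psi\hat a_\mu,
\qquad X_\kappa=e_\kappa^*QV-2\nabla_\kappa V .
\end{equation}

Fix $x\in Y\setminus Z$, and write $(X,X')=\int_{\Yh}\tr_SXX'^*$. We pair (\ref{key}) with $\chi$. Two integrations by parts on $\Yh$ are needed:
\begin{equation}\label{parts}
(\Qh X_\kappa,\chi)=0,\qquad (e_\kappa V,\chi)=\tfrac14(e_\kappa V,\Dh\psi)=\tfrac14(e_\kappa\Dh V,\psi).
\end{equation}
They use (\ref{f2}) and (\ref{f4}).

To justify them, insert a cutoff vanishing within distance $\epsilon$ of $\Zh$ and for $|z_3|\ge1/\epsilon$. The errors at infinity tend to zero, by Lemmas \ref{lem:local} and \ref{lem:V}. Near $\Zh$, the $k$th derivatives of the cutoff are $O(\epsilon^{-k})$ on a set of volume $O(\epsilon^3)$. On that set,
\[
\psi=O(1),\qquad \chi,\ \nh\psi=O(1/\epsilon),\qquad V,\ X_\kappa=o(1/\epsilon).
\]
So every error term is $o(1)$. The other integrals converge absolutely, because $\hat a$, $\chi$ and $V$ are in $L^2(\Yh)$ and $\psi$ is bounded.

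Combining (\ref{key}), (\ref{parts}) and Lemmas \ref{lem:norm} and \ref{lem:pot}, we obtain
\begin{equation}\label{aback}
a_\kappa=-i\int_{\Yh}\tr_S\bigl(e_\kappa e_\mu^*\chi\hat a_\mu\psi^*-e_\mu e_\kappa^*\psi\hat a_\mu\chi^*\bigr).
\end{equation}

Pair (\ref{aback}) with $a_\kappa$ over $Y$, and pair (\ref{ahat}) with $\hat a_\mu$ over $\Yh$. Both give the same double integral:
\[
\|a\|^2=i\iint\tr\bigl(a_\nu e_\nu e_\mu^*\chi\hat a_\mu\psi^*-a_\nu e_\mu e_\nu^*\psi\hat a_\mu\chi^*\bigr)=\|\hat a\|^2 .
\]
The order of integration can be exchanged, since
\[
\Bigl(\iint|a||\chi||\hat a||\psi|\Bigr)^2\le\iint|a|^2|\chi|^2\cdot\iint|\hat a|^2|\psi|^2\le C\|a\|^2\|\hat a\|^2 .
\]

Finally, write formula (\ref{ahat}) for the monopole $\Eh$, whose zero modes are given by (\ref{primes}). By (\ref{dagger}), it is the right-hand side of (\ref{aback}). So the derivative of the transform of $\Eh$ sends $\hat a$ back to $a$. Exchanging the roles of $E$ and $\Eh$ shows that $a\mapsto\hat a$ is onto. This proves part 3.\qed

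\section{Spectral curves and birational maps}\label{sec:spec}

Fix a primitive vector $v=\ell\partial_2$. The vector $\gamma=(0,\ell,0,0)$ is primitive in the lattice of $\Yh$. The circles in this direction are parameterized by
\[
\hat p=e^{\ell\zeta},\qquad\zeta=z_3+iz_2 .
\]
The holonomy $\hat M$ is that of $\nh_1-i\nh_0$, which is a multiple of $\nh_0+i\nh_1$. We compute it through Dolbeault cohomology, in the manner of \cite[Chap.~3]{DK}.

\begin{proof}[Proof of Theorem \ref{thm:main}, part 4]
Choose $q_0$ generic, and choose $z$ with $e^{\ell\zeta}=q_0$. The whole circle through $z$ then avoids $\Zh$. Let $p_0\notin p(Z)$ be a zero of order $k$ of $\det(q_0-M(p))$. Let $U$ be a small disc about $p_0$ containing no other zero.

Over $U$, consider the complex
\[
u\mapsto(D_1u,D_2u),\qquad(\alpha_1,\alpha_2)\mapsto D_1\alpha_2-D_2\alpha_1 .
\]
On the product of $U$ with an interval, it resolves the holomorphic sections over $U$. By the Mayer--Vietoris sequence for the circle, its first cohomology $\mathcal K$ is the cokernel of $q_0-M$ on holomorphic sections. So $\mathcal K$ has dimension $k$, and $p-p_0$ acts nilpotently on it.

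The operator $D_2$ is invertible on every circle over $U\setminus\{p_0\}$. As in the proof of Lemma \ref{lem:decay}, each class in $\mathcal K$ therefore has a representative $\alpha$ with compact support. For the same reason, two such representatives differ by $Q(u,0)$ with $u$ of compact support.

A cocycle $\alpha$ is orthogonal to every $Q(0,u')$, so $\alpha=P\alpha+Q(u,0)$ for some $u\in\W$. It follows that $\alpha\mapsto P\alpha$ embeds $\mathcal K$ in $\Eh_z$.

Now increase $z_0+iz_1$ by $\omega$. Then $e^{-i\omega t}\alpha$ is a cocycle for the new operators. It depends holomorphically on $\omega$, as does $u\mapsto Q(u,0)$. So the section $P(e^{-i\omega t}\alpha)$ of $\Eh$ is killed by $\nh_0+i\nh_1$. It is also invariant under translation in $z_0$.

At $\omega=i\ell$ the cocycle is $e^{\ell t}\alpha$, and $\Eh_{z+\gamma}$ is identified with $\Eh_z$ by multiplication by $e^{i\ell x_1}$. Hence $\hat M$ acts on $\mathcal K$ as multiplication by $p$. Thus $p_0$ is an eigenvalue of $\hat M$ at $\hat p=q_0$, of multiplicity at least $k$.

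So each component of $\Sigma(E)$ on which $q$ is not constant appears, transposed, in $\Sigma(\Eh)$, with at least the same multiplicity. By part 2, the same holds with $E$ and $\Eh$ exchanged.
\end{proof}

Since $T$ has area $2\pi$, the map
\[
(x_0,x_1,x_2,x_3)=(z_3,z_2,-z_1,-z_0)
\]
identifies $\Yh$ with $Y$. It preserves the orientation of $\R^4$ and reverses the circles used above. The Nahm transform then acts on the monopoles on $Y$, and it acts on spectral curves by
\[
\sigma(p,q)=(q,1/p).
\]
Cherkis and Ward \cite{CW} combine $\sigma$ with twists by smooth abelian monopoles to obtain the modular group. Because Theorem \ref{thm:main} allows arbitrary Dirac weights, we can also twist by singular abelian monopoles, and the group becomes much larger.

Let $\mathcal M$ be the set of isomorphism classes of irreducible doubly periodic monopoles on $Y$ with $\HH(E)\ne0$.

\begin{corollary}
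Fix a primitive $v\in\Lambda_T$. Let $g$ be a birational map of the plane preserving $dp\wedge dq/pq$. There is a bijection of $\mathcal M$, composed of Nahm transforms and twists by abelian monopoles, whose derivative is an isometry of the spaces $\HH$, and which acts by $g$ on the components of positive genus of the spectral curves.
\end{corollary}

\begin{proof}
A monopole of rank one has $\HH=0$, since its deformations are $L^2$ harmonic functions on $Y$. So the elements of $\mathcal M$ have no flat factor. The transform is an additive equivalence, so it preserves irreducibility. Theorem \ref{thm:main} thus proves the corollary for $g=\sigma$.

Tensoring with an abelian monopole does not change $\operatorname{End}E$ or $\HH(E)$. It acts on spectral curves by $(p,q)\mapsto(p,m(p)q)$, where $m$ is the holonomy of the abelian monopole. Flat monopoles give all constant $m$. A line bundle of degree one on $T$ with constant curvature, together with a linear Higgs field, gives a constant multiple of $p$.

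To obtain $m=1+p$, take a harmonic function on $Y$ of linear growth, with a single pole $\pm1/2\rho$ above $p=-1$. Add a multiple of $t$ so that its flux through the horizontal tori lies in $2\pi\Z$. Multiplied by $i$, it is the Higgs field of an abelian monopole. The holonomy is a rational function whose only zero or pole in $\C^*$ is a simple one at $p=-1$. Dualizing if necessary, and twisting by the previous examples, gives $m=1+p$.

By Blanc's theorem \cite{Blanc}, the group of birational maps preserving $dp\wedge dq/pq$ is generated by $\mathrm{SL}(2,\Z)$, the torus $(\C^*)^2$, and the map $(p,q)\mapsto(q,(1+q)/p)$. These generators and their inverses are composites of $\sigma$ and of the twists just described. Curves of positive genus are neither lines nor contracted by birational maps, so part 4 of Theorem \ref{thm:main} applies to them at every step.
\end{proof}

\end{document}
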